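\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{question}[thm]{Question}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}\newcommand{\bL}{\mathbb L}
\newcommand{\bD}{\mathbb D}\newcommand{\bF}{\mathbb F}
\newcommand{\sX}{\mathscr X}\newcommand{\sC}{\mathscr C}
\newcommand{\sF}{\mathscr F}\newcommand{\sR}{\mathscr R}
\newcommand{\fm}{\mathfrak m}\newcommand{\fz}{\mathfrak z}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\Li}{\operatorname{Li}}

\title[D-equivalent K3 surfaces which are not L-equivalent]{Derived equivalent K3 surfaces which are not $\bL$-equivalent, in every possible Picard number}
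\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $\rho\leq 11$ we find arbitrarily many derived equivalent complex K3 surfaces of Picard number $\rho$ which are pairwise not $\bL$-equivalent. Hence the conjecture of Kuznetsov and Shinder holds for all K3 surfaces of Picard number $\rho$ if and only if $\rho\geq12$. The obstruction is a motivic measure, built from quantum cohomology, which records connected components of the real locus of the K\"ahler moduli space.
\end{abstract}
\maketitle

\section{Introduction}
We write $K_0(\Var/\bC)$ for the Grothendieck ring of complex varieties. It is generated by classes $[X]$, subject to $[X]=[Z]+[X\setminus Z]$ for $Z\subset X$ closed, and $\bL$ stands for the class of the affine line. Borisov \cite{Bor} discovered that $\bL$ is a zero divisor by using a pair of derived equivalent varieties. This suggests comparing two relations.

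\begin{defn}
Smooth projective varieties $X$ and $Y$ are $\bL$-equivalent if $[X]-[Y]$ is killed by a power of $\bL$. They are $\bD$-equivalent if $\bD^b(X)\cong\bD^b(Y)$.
\end{defn}

Kuznetsov and Shinder conjectured that $\bD$-equivalent simply connected varieties are $\bL$-equivalent \cite[Conjecture 1.6]{KS}. The implication fails for abelian varieties \cite{Ef,IMOU}, and Meinsma \cite{Me} disproved the conjecture with hyperk\"ahler manifolds of higher dimension. These results leave open the case of K3 surfaces, which was the main testing ground.

\begin{problem}\label{problem}
Are $\bD$-equivalent K3 surfaces $\bL$-equivalent?
\end{problem}

The answer is positive for very general K3 surfaces of degree $12$ \cite{HL,IMOU}, for pairs of degrees $8$ and $2$ \cite{KS}, for the pairs obtained from Verra fourfolds by Kapustka, Kapustka and Moschetti \cite{KKM}, and for elliptic K3 surfaces of index five \cite{SZ}. The counterexamples above are all detected by integral Hodge structures, and no such argument is available for K3 surfaces. Indeed, Lin, Sechin and Shinder \cite{LSS} announce that even the integral Chow motives of $\bD$-equivalent K3 surfaces become isomorphic after adding Tate motives. Our main result is the following.

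\begin{thm}\label{main}
Let $1\leq\rho\leq 11$ and $k\geq1$. There is a family of K3 surfaces with $20-\rho$ moduli whose very general member has Picard number $\rho$ and is $\bD$-equivalent to $2^k$ K3 surfaces with linearly independent classes in the $\bF_2$-vector space
\[K_0(\Var/\bC)/(2,\ \bL-1).\]
In particular, no two of these $2^k$ surfaces are $\bL$-equivalent.
\end{thm}

For $\rho\geq12$, $\bD$-equivalent K3 surfaces are isomorphic \cite[Chapter 16]{Hu}, so the range is optimal. The families are explicit. For instance, a very general K3 surface with Picard lattice $U(17)$ is not $\bL$-equivalent to its relative Jacobian of degree $3$, see Corollary \ref{examples}.

The proof uses quantum cohomology. The big quantum cohomology of a variety splits into irreducible factors, and by Iritani's theorem \cite{Ir1} these are additive under blowups. The idea of counting them is the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}; the expectation that atomic decompositions give a measure sending $\bL$ to $1$ is also stated in \cite{LSS}. The quantum product of a K3 surface is the cup product, so we need three further steps.
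\begin{itemize}
\item A relation between very general K3 surfaces spreads out to a relation between K3-fibred threefolds. Their Gromov--Witten invariants are given by Noether--Lefschetz theory \cite{MP,KMPS} and form an automorphic object, as in the work of Harvey--Moore \cite{HM} and Borcherds \cite{Bo1}.
\item This object is rigid enough for a factor of quantum cohomology to determine a point of the K\"ahler moduli space $V$ of the fibre. We count the real points so obtained, modulo $2$, on each component of $V(\bR)$.
\item Fourier--Mukai partners correspond to cusps of $V$ \cite{Ma}. A Legendre symbol shows that suitable cusps lead to different real components.
\end{itemize}

\textbf{Plan of the paper.} Section \ref{sec:back} fixes the lattices and recalls the blowup formula. Section \ref{sec:real} studies $V(\bR)$. In Section \ref{sec:family} we construct the threefolds and prove the rigidity statement. The measure is defined in Section \ref{sec:measure}, and Theorem \ref{main} is proved in Section \ref{sec:proof}. Section \ref{sec:more} compares the result with the Verra examples.

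\section{Background and notations}\label{sec:back}

\textbf{Lattices.} Fix distinct primes $p_1,\dots,p_k\equiv1\pmod 8$ and let $n$ be their product. The letter $p$ always denotes one of them. Thus $p\geq17$, and $-1$ and $2$ are squares modulo $p$. Put
\[L_0=U\oplus E_8(-1)\oplus\langle-2\rangle,\qquad T_0=U\oplus E_8(-1)\oplus\langle2\rangle,\]
and let $L=L_0(n)$, $T=T_0(n)$. These lattices have signatures $(1,10)$ and $(2,9)$. They contain no roots, that is, no vectors of square $-2$. Since $T$ and $L(-1)$ are isometric over every $\bZ_\ell$, we can and do fix a gluing of $L$ and $T$ to the K3 lattice \cite{Ni}. Let
\[M=U\oplus L=\{(a,x,b): a,b\in\bZ,\ x\in L\},\qquad (a,x,b)^2=x^2-2ab.\]
The discriminant groups of $L$, $M$ and $T$ are identified with one group $A\cong(\bZ/n)^{11}\times\bZ/2$.

For $v=(a,x,b)\in M[1/2]$ let $\bar v=(a,b)\bmod p$ be its image in the hyperbolic plane $\bar U=M/(M\cap pM^\vee)$ over $\bF_p$. Suppose that $v^2\in\{0,2\}$ and $\bar v\neq0$. Then $ab\equiv0$ or $-1$, so the nonzero coordinates of $\bar v$ have a common Legendre symbol $\chi_p(v)$. We set $\chi(v)=(\chi_{p}(v))_{p\mid n}\in\{\pm1\}^k$.

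\medskip
\textbf{Partners and cusps.} Let $N\subset L$ be a primitive sublattice of signature $(1,\rho-1)$. We call $w\in U\oplus N$ \emph{standard} if $w^2=0$ and $(w,U\oplus N)=\bZ$. Then $w$ lies in a hyperbolic plane $U_w\subset U\oplus N$, and $M=U_w\oplus L_w$ with $L_w$ in the genus of $L$. If $X$ is an $N$-polarized K3 surface, then $w$ is a Mukai vector on $X$. We denote by $X_w$ the K3 surface with second cohomology $w^\perp/w$. It is $\bD$-equivalent to $X$ by the theorem of Mukai and Orlov \cite[Chapter 16]{Hu}. The vector $(0,0,1)$ gives $X$ itself.

Let $D$ be the period domain of $M$. We write it as a tube domain by means of $e^\xi=(1,\xi,\xi^2/2)$, where $\xi\in L_\bC$ and $y=\operatorname{Im}\xi$ lies in the positive cone, and we put $z=2\pi i\xi$. Every standard $w$ gives such coordinates, with $L_w$ in place of $L$. Let $\tilde\Gamma$ be the kernel of $O(M)\to O(A)$, and $\Gamma\subset\tilde\Gamma$ the subgroup of index two preserving $D$. The elements of $\tilde\Gamma\setminus\Gamma$, composed with complex conjugation, define a real structure on the variety $\Gamma\backslash D$. In the coordinates at $w$, the element acting as $-1$ on $U_w$ and $1$ on $L_w$ gives the map $\xi\mapsto-\bar\xi$.

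Let $V^\circ\subset\Gamma\backslash D$ be a dense open subset, defined over $\bR$, over which $\Gamma$ acts freely. Let $V$ be a smooth projective compactification of $V^\circ$ over $\bR$ with simple normal crossing boundary. By \cite{BB} and Koecher's principle, $\Gamma$-invariant meromorphic functions on $D$ are rational. An element of $\bR(V)$ is a quotient of holomorphic modular forms whose expansions $\sum a_\beta e^{\beta\cdot z}$ at $w$ have real coefficients, with $\beta\in L_w^\vee$ in the closed positive cone.

\medskip
\textbf{Quantum cohomology.} By a \emph{germ} over a field $K\supset\bR$ we mean a formal $F$-manifold $\operatorname{Spf}K[[x_1,\dots,x_m]]$ with unit and Euler field $\mathsf E$. If $K$ is algebraically closed, a germ is uniquely a product of irreducible ones, corresponding to the local factors of its tangent algebra at the origin \cite[Theorem 2.11]{He}.

Let $W$ be smooth, projective and connected. Choose a homogeneous basis of $H^{\rm ev}(W,\bQ)$, and give the coordinate dual to a class in $H^{2j}$ the degree $1-j$. Denote by $u_i$ the coordinates with $j\geq2$. Let $R_W$ be the domain of finite sums of homogeneous series $\sum_d f_d(u)Q^d$. Here $f_d\in\bR[u]$, the class $d$ runs over the integral points of the closed cone of curves, and $\deg Q^d=c_1(W)\cdot d$. Let $K_W$ be its fraction field.

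By the divisor equation, the structure constants of the big quantum product on $H^{\rm ev}(W)$ lie in $R_W$, and differentiation along $h\in H^2$ is the derivation $Q^d\mapsto(h\cdot d)Q^d$. Taylor expansion gives a germ $\mathcal Q(W)$ over $K_W$. Its Euler field is $c_1(W)$ plus the grading field of the coordinates. Adding a constant multiple of the unit to $\mathsf E$ will never matter, and we ignore such changes.

Let $\pi:\tilde W\to W$ be the blowup along a smooth connected $i:Z\hookrightarrow W$ of codimension $r\geq2$, with exceptional divisor $E$. Let $\tau$ be the coordinates on $H^{\rm ev}(\tilde W)$ and $Q$ the Novikov variable of $W$. Let $\sR$ be the ring of finite sums of homogeneous elements of $\bC[s^{\pm1}][[Q,\tau]]$, where $\deg s=1$.

\begin{thm}[Iritani]\label{iritani}
There are homogeneous formal maps $\sigma(\tau;s)$ and $\varsigma(\tau;s)$, with values in $H^{\rm ev}(W)$ and $H^{\rm ev}(Z)$ and coordinates in $\sR$, with the following properties. Let $\zeta$ run over the $(r-1)$-th roots of unity.
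\begin{enumerate}
\item Their coefficients are rational, and their $H^2$-components vanish at $Q=\tau=0$.
\item The map $\tau\mapsto\bigl(\sigma(\tau;s),(\varsigma(\tau;\zeta s))_\zeta\bigr)$ has invertible Jacobian at $Q=\tau=0$.
\item This map identifies the quantum product and the Euler field of $\tilde W$ with those of $W$ and of $r-1$ copies of $Z$. The Novikov monomials of $\tilde W$ and of the copies of $Z$ are sent to
\[Q^{\pi_*d}\bigl((-1)^rs^{r-1}\bigr)^{-E\cdot d}\quad\text{and}\quad Q^{i_*d}(-\zeta s)^{-c_1(N_{Z/W})\cdot d}.\]
\end{enumerate}
\end{thm}

This is \cite[Theorem 5.18]{Ir1}, restricted to even cohomology. The elements $\zeta s$ are the $\lambda_j$ of that paper, and we have absorbed its constants $h_{Z,j}$ into the Novikov monomials. The coefficients are rational because the maps are obtained by Birkhoff factorization from series with coefficients in $\bQ[\lambda_j^{\pm1}]$, see \cite[Section 5.8]{Ir1} and \cite{Ir2}.

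Evaluation at these parameters defines homomorphisms from $R_{\tilde W}$, $R_W$ and each copy of $R_Z$ to $\sR$. They are injective, by (2) and the linear independence of exponentials over polynomials. So over $\operatorname{Frac}\sR$ we have
\begin{equation}\label{product}
\mathcal Q(\tilde W)\cong\mathcal Q(W)\times\prod_\zeta\mathcal Q(Z).
\end{equation}

\section{Real points of the K\"ahler moduli space}\label{sec:real}
We show that $\chi$ defines a locally constant function on $V(\bR)$.

\begin{lem}\label{invariance}
The symbol $\chi$ is invariant under $\tilde\Gamma$.
\end{lem}
\begin{proof}
An element $\gamma\in\tilde\Gamma$ acts on $\bar U$ by $(a,b)\mapsto(ta,t^{-1}b)$, possibly followed by the exchange of the coordinates. We must show that $t$ is a square. Let $\theta$ be the spinor norm, with value $v^2/2$ on the reflection in $v$. The isometries of $M\otimes\bZ_p$ acting trivially on $\bar U$ and on the discriminant group form a pro-$p$ group, so $\theta$ is trivial on them. Lifting the action on $\bar U$ to $U\otimes\bZ_p$, we find that $\theta(\gamma)$ is the class of the unit $\pm t$ in $\bQ_p^*/\bQ_p^{*2}$. It is also a unit at every prime not dividing $2n$, as $M$ is unimodular there. Hence $\theta(\gamma)\in\{\pm1,\pm2\}$ modulo rational squares, and $t$ is a square modulo $p$.
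\end{proof}

Call an involution $\gamma\in\tilde\Gamma$ a \emph{mirror} if its $(-1)$-eigenlattice $M_\gamma$ has exactly one positive direction.

\begin{lem}\label{mirror}
Let $\gamma$ be a mirror. Then either $M_\gamma\cong\langle2\rangle$, or $M_\gamma[1/2]$ is a hyperbolic plane over $\bZ[1/2]$. All primitive vectors of $M_\gamma[1/2]$ of square $0$ or $2$ have the same symbol, which we denote by $\chi(\gamma)$.
\end{lem}
\begin{proof}
For $v\in M^\vee$ we have $v-\gamma v\in M$. Since $M^\vee$ projects onto $M_\gamma^\vee$, this gives $2M_\gamma^\vee\subset M_\gamma$. So $M_\gamma/p$ is nondegenerate and embeds in $\bar U$, and the rank is at most two. In rank one we get $\langle2\rangle$. In rank two the lattice is even and indefinite, so its determinant is $-1$ or $-4$. Then $M_\gamma[1/2]$ has an isotropic basis $w,w'$ with $(w,w')=1$. Up to order, $\bar w=(a,0)$ and $\bar w'=(0,-a^{-1})$. The vectors in question are $tw$, $tw'$ and $tw+t^{-1}w'$ with $t=\pm2^j$, and $t$ is a square modulo $p$.
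\end{proof}

\begin{lem}\label{unipotent}
If $\gamma_0,\gamma_1$ are mirrors and $\gamma_0\gamma_1$ is quasi-unipotent, then $\chi(\gamma_0)=\chi(\gamma_1)$.
\end{lem}
\begin{proof}
Put $M_i=M_{\gamma_i}[1/2]$, with $m=\operatorname{rk}M_1\leq\operatorname{rk}M_0$, and let $P:M_1\to M_0$ be the orthogonal projection. On $M_1$ we have $4P^*P=2+\gamma_0\gamma_1+\gamma_1\gamma_0$. So the eigenvalues of $4P^*P$ are algebraic integers in $[0,4]$.

Suppose that $M_0$ has rank two. Then $M_0/p=\bar U$, so $\overline{Pv}=\bar v$ and $P^*P\equiv1\pmod p$. The trace of $4P^*P$ is an integer in $[0,4m]$ congruent to $4m$ modulo $p$. It therefore equals $4m$, and $P^*P$ is unipotent. If $m=1$, then $P$ sends a vector of square $2$ to another one. If $m=2$, then $P$ is an isomorphism. Moreover the self-adjoint unipotent operator $P^*P$ fixes a primitive isotropic vector $w$, and then $Pw$ is primitive and isotropic. In both cases the symbols agree.

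Suppose that $M_0$ and $M_1$ are generated by $v_0,v_1\in M$ of square $2$. Then $j=(v_0,v_1)$ satisfies $j^2\leq4$, and changing a sign we may assume $j\in\{-1,0,2\}$. If $t$ is the ratio of the first coordinates of $\bar v_0$ and $\bar v_1$, then $t+t^{-1}\equiv j$. Hence $(1+t)^2\equiv(2+j)t$ with $2+j\in\{1,2,4\}$, so $t$ is a square.
\end{proof}

\begin{prop}\label{components}
There is a locally constant function $\chi:V(\bR)\to\{\pm1\}^k$ with the following property. For every standard $w$, it equals $\chi(w)$ at the points of $V^\circ$ with purely imaginary coordinate $\xi$ at $w$.
\end{prop}
\begin{proof}
Lift a point of $V^\circ(\bR)$ to $D$. A unique $\gamma\in\tilde\Gamma\setminus\Gamma$ sends the lift to its complex conjugate. It is an involution and acts on the corresponding positive plane as a reflection, so it is a mirror. By Lemma \ref{invariance}, $\chi(\gamma)$ does not depend on the lift. This gives a locally constant function on $V^\circ(\bR)$. At purely imaginary points $M_\gamma=U_w$, so the value is $\chi(w)$.

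Removing a subset of real codimension two does not disconnect a manifold. So it remains to cross the boundary at a real point where it is smooth. Take a transversal disc, stable under conjugation, and lift the punctured disc to a map from the upper half plane to $D$. The two real half-axes give mirrors $\gamma_0,\gamma_1$ whose product is the monodromy. This is quasi-unipotent by Borel's theorem \cite[Lemma 4.5]{Sch}, and Lemma \ref{unipotent} applies.
\end{proof}

\section{The family of K3 surfaces}\label{sec:family}
Let $\sF$ be the quotient of the period domain of $T$ by the isometries preserving it and acting trivially on $A$. This group is torsion free, so $\sF$ is smooth of dimension $9$. We denote its Hodge bundle by $\omega$. For a standard $w\in M$, choose a positive $h_w\in L_w$ which is not orthogonal to any $\beta\in L_w^\vee$ with $-2\leq\beta^2<0$. As $T$ has no roots, no algebraic root is orthogonal to $h_w$ at any point of $\sF$. Therefore $\sF$ carries a smooth projective family of the surfaces $X_w$, polarized by $h_w$, see \cite{Do,AE}.

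For $\alpha\in A$ and $m>0$, let $H_{\alpha,m}\subset\sF$ be the Heegner divisor of the vectors $t\in T^\vee$ of class $\alpha$ with $t^2=-2m$. Given a complete curve $B\to\sF$, put $\nu_\alpha(m)=B\cdot H_{\alpha,m}$. A \emph{root class} is the class in $A$ of a vector $\delta/n$, where $\delta$ is a root of $T_0$.

\begin{lem}\label{curve}
There is a smooth complete curve $B\subset\sF$ of positive genus, not contained in any Heegner divisor, such that the numbers $\nu_\alpha(1/n)$, for root classes $\alpha$ taken up to sign, are positive and pairwise distinct.
\end{lem}
\begin{proof}
The Baily--Borel boundary has dimension at most one. Very general hyperplane sections thus give a smooth complete surface $\Sigma\subset\sF$, meeting each $H_\alpha=H_{\alpha,1/n}$ in a curve. Distinct roots of $T_0$ which are congruent modulo $n$ satisfy $\delta\cdot\delta'\equiv-2\pmod n$. They do not span a negative definite plane, so their hyperplanes are disjoint. Hence $H_\alpha$ is smooth with normal bundle $\omega^{-1}$, and $H_\alpha^2<0$ on $\Sigma$. For $\alpha'\neq\pm\alpha$ there is no common component, so $H_\alpha\cdot H_{\alpha'}\geq0$. The curves are therefore numerically distinct. Choose an ample class on $\Sigma$ having distinct degrees on them, and take $B$ very general in a large multiple of it.
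\end{proof}

These properties persist under finite covers. From now on $B$ is any smooth connected finite cover of such a curve, and $\sX_w\to B$ is the pullback of the family of the $X_w$. It is a smooth projective threefold. If $\mathsf f$ is the class of a fibre, then
\[c_1(\sX_w)=-\varepsilon\mathsf f,\qquad \varepsilon=2g(B)-2+\deg\omega|_B>0.\]
At a very general point of $B$ the Hodge structure $T_\bQ$ is irreducible, and it is not constant along $B$. So it has no monodromy invariants, and $H^2(\sX_w,\bQ)\cong(L_w)_\bQ\oplus\bQ\mathsf f$. All rational curves lie in fibres.

Put $\nu_0(0)=-\deg\omega|_B$, and $\nu_\alpha(0)=0$ for $\alpha\neq0$. By \cite{Bo2} the series
\[f=\frac1{q\prod_{j\geq1}(1-q^j)^{24}}\sum_{\alpha,m}\nu_\alpha(m)q^m\mathbf e_\alpha=\sum_{\alpha,m}c_\alpha(m)q^m\mathbf e_\alpha\]
is a weakly holomorphic modular form of weight $-13/2$ for the Weil representation of $M$. It does not depend on $w$. For $\lambda\in M^\vee$ we write $c(\lambda)=c_\lambda(\lambda^2/2)$. The Gromov--Witten/Noether--Lefschetz correspondence and the Yau--Zaslow formula \cite{MP,KMPS} state that the genus zero BPS number of $\sX_w$ in a fibre class $\beta\in L_w^\vee$ with $\beta\cdot h_w>0$ is $c(\beta)$. The genus zero potential at $z+t\mathsf f\in H^2$ is thus
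\begin{equation}\label{potential}
\frac16\int_{\sX_w}z^3+\frac{tz^2}2+\sum_{\beta\cdot h_w>0}c(\beta)\Li_3(Q^\beta e^{\beta\cdot z}).
\end{equation}
Since $c(-\beta)=c(\beta)$, we may assume that $h_w$ lies in the positive cone used for $D$.

\subsection{An automorphic cubic form}
A \emph{conformal cubic} on a manifold, possibly formal, consists of a nondegenerate quadratic form on the tangent bundle and a cubic form on its null cone. The pair is taken up to multiplication by a common invertible function. We identify the cubic form with its trace-free extension. A function $F(z)$ defines the conformal cubic $(dz^2,\partial^3F)$.

This construction is compatible with $O(M_\bC)$. Indeed, for a null vector $v$ the map $t\mapsto e^{\xi+tv}$ is affine linear. So $\partial_v^{j+1}$ is an invariant operator on functions which are homogeneous of degree $j$ on the cone over $D$, and we regard $F$ as having degree two. We use two classical facts in dimension at least three. The functions killed by all $\partial_v^2$ with $v$ null are the linear functions of $e^\xi$. Every conformal map, even a formal one, is induced by an element of $O(M_\bC)$ (Liouville's theorem).

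The next statement is a form of the one-loop computation of Harvey and Moore \cite{HM}. We derive it from \cite{Bo1}.

\begin{prop}\label{cubic}
There is a $\Gamma$-invariant meromorphic conformal cubic $\sC=(dz^2,C)$ on $D$ with the following properties.
\begin{enumerate}
\item For each standard $w$ there is a real cubic polynomial $P_w$ such that, for $y$ large and close to the ray of $h_w$,
\[C=-\frac1\varepsilon\,\partial^3\Bigl(P_w(z)+\sum_{\beta\cdot h_w>0}c(\beta)\Li_3(e^{\beta\cdot z})\Bigr).\]
\item There is a constant $\kappa\neq0$ such that the polar part of $C(v)$ at any $\xi_0\in D$ is
\[\kappa\sum_{0\neq\lambda\in M^\vee,\ (\lambda,e^{\xi_0})=0}c(\lambda)\,\frac{(\lambda,\partial_ve^\xi)^3}{(\lambda,e^\xi)}.\]
\end{enumerate}
\end{prop}
\begin{proof}
Write $q=e^{2\pi i\tau}$. The almost holomorphic form $\bigl(q\frac d{dq}+\frac{13}{8\pi\operatorname{Im}\tau}\bigr)f$ has weight $-9/2$. Let $\Phi$ be its regularized theta lift \cite[Section 6]{Bo1}. It is a real $\Gamma$-invariant function on $D$, real analytic away from a locally finite union of hyperplanes. Put $G=y^2\Phi$. As $2y^2=(e^\xi,e^{\bar\xi})$, this is an invariant function of bidegree $(1,1)$ on the cone. By \cite[Theorem 6.2]{Bo1}, near $\xi_0$ it differs by a real analytic function from
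\begin{equation}\label{singular}
\sum_{\lambda}c(\lambda)\Bigl(\tfrac{13}4|(\lambda,e^\xi)|^2-\tfrac12\lambda^2y^2\Bigr)\log|(\lambda,e^\xi)|^2,
\end{equation}
with $\lambda$ as in (2). The Fourier expansion at $w$ is given by \cite[Theorem 7.1]{Bo1}. Only the Bessel functions $K_{1/2}$ and $K_{3/2}$ occur, and in the region of (1) it reads
\begin{multline}\label{fourier}
G=P(y)+|y|P'(y)+\mathrm{const}\\
+2\operatorname{Re}\sum_{\beta\cdot h_w>0}c(\beta)\Bigl(\beta^2y^2\Li_1+\frac{13\,\beta\cdot y}{2\pi}\Li_2+\frac{13}{4\pi^2}\Li_3\Bigr)(e^{\beta\cdot z}).
\end{multline}
The first two terms come from the lift for $L_w$, which is a polynomial of degree at most three in $y/|y|$ by \cite[Theorem 10.3]{Bo1}. So $P$ is a real cubic form and $P'$ is a quadratic form.

Call a function \emph{split} if it is locally of the form $(\Xi(\xi),e^{\bar\xi})+(\Xi'(\bar\xi),e^\xi)$, where $\Xi$ and $\Xi'$ are holomorphic with values in $M_\bC$. Equivalently, it is killed by $\partial_v^2\bar\partial_{v'}^2$ for all null $v,v'$. The expression \eqref{singular} is split. So is every term of \eqref{fourier}, except possibly $|y|P'(y)$.

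We claim that $P'=0$. By analytic continuation, the $\Gamma$-invariant tensor $\Theta=\partial_v^2\bar\partial_{v'}^2G$ agrees everywhere with the tensor of $|y|P'(y)$. It is therefore invariant under real translations. The Lie algebra of its stabilizer in $SO(M_\bR)$ is then nonzero and normalized by the lattice $\Gamma$, so it is the whole simple Lie algebra. But the dilation $\xi\mapsto t\xi$ multiplies $P'(y)/|y|$, and hence $\Theta$, by $t$. Thus $\Theta=0$. It follows that each $\partial_v^2(|y|P')$ is a polynomial. Being $|y|$ times a rational function, it vanishes. The same argument now gives $P'=0$.

So $G$ is split away from the hyperplanes. The map $\Xi$ is determined up to a linear function of $e^\xi$, and $F=(\Xi,e^\xi)$ is determined up to a quadratic form in $e^\xi$. Hence $\partial_v^3F$, for $v$ null, is well defined and $\Gamma$-invariant. To compute $F$, we take the part of $G$ which is linear in $e^{\bar\xi}$ and replace $\bar\xi$ by $\xi$. In \eqref{fourier} this gives $\frac{13}{4\pi^2}\sum c(\beta)\Li_3$, plus a real cubic in $z$ and a constant. In \eqref{singular} it gives $\frac{13}4\sum c(\lambda)(\lambda,e^\xi)^2\log(\lambda,e^\xi)$. The difference between $G$ and \eqref{singular} is real analytic and split, so it contributes a holomorphic term. We take $C=-\frac{4\pi^2}{13\varepsilon}\partial^3F$.
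\end{proof}

Multiplying $dz^2$ and $C$ by the square of $du$ for the dual form, with $u\in\bR(V)$ general, makes both of them invariant tensors. They are real by (1). So $\sC$ descends to a conformal cubic on a dense open subset $V'\subset V^\circ$, defined over $\bR$.

\subsection{Rigidity}
We allow a rational error term in the next statement. This saves us from comparing $P_w$ with the intersection form of $\sX_w$.

\begin{prop}\label{rigid}
Let $g\in O(M_\bC)$ send a point $\xi_0\in D$ into $D$. Suppose that $g^*\sC=(dz^2,C+C')$ near $\xi_0$, where the coefficients of $C'$ are rational functions of $z$. Then $g\in\pm\Gamma$.
\end{prop}
\begin{proof}
For a hyperplane $H$ of $D$ put $m(H)=\sum_{\lambda\in M^\vee,\,\lambda^\perp=H}|\lambda^2|\,c(\lambda)$. By Proposition \ref{cubic}(2), this number measures the pole of $C$ along $H$. Let $\lambda^2<0$. The definition of $f$ gives $c(\lambda)=-\deg\omega|_B<0$ if $\lambda$ is a root of $M$, and $c(\lambda)=\nu_\lambda(1+\lambda^2/2)\geq0$ if $\lambda^2>-2$. In all other cases $c(\lambda)=0$. So $m(H)<0$ forces $H$ to be orthogonal to a root. Conversely, $m(\lambda^\perp)<0$ for $\lambda$ in the set $\Delta$ of roots of $M$ which are primitive in $M^\vee$.

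\emph{Step 1: $g$ preserves $D$.} We view $D$ as a convex bounded domain in a chart of the quadric. Every orbit $\Gamma o$ in $D$ accumulates at every $x\in\partial D$. Indeed, choose a one-parameter subgroup with $a_to\to x$. By Moore's ergodicity theorem, for almost every $h$ near $1$ there are $\gamma_j\in\Gamma$ and $t_j\to\infty$ with $\gamma_j^{-1}ha_{t_j}\to1$. The invariant metric dominates the Euclidean one, so $\gamma_jo\to hx$, and we let $h\to1$. No open piece of $\partial D$ is covered by finitely many hyperplanes. Hence infinitely many polar hyperplanes of $C$ meet $O\cap D$, for every neighbourhood $O$ of a boundary point.

Let $D'=g^{-1}D$, and let $\Omega$ be the component of $D\cap D'$ containing $\xi_0$. The assumed identity holds on $\Omega$. If $\Omega\neq D$, there is a point $x\in D\cap\partial\Omega$, and it lies in $\partial D'$. Choose a neighbourhood $O$ of $x$, relatively compact in $D$, with $O\cap D'$ connected. Then $O\cap D'\subset\Omega$. There $g^*\sC$ has poles on infinitely many hyperplanes, while the poles of $C+C'$ lie on finitely many algebraic hypersurfaces. This is a contradiction. So $\Omega=D$, and by symmetry $\Omega=D'$. It follows that $g$ is real, and that $m(gH)=m(H)$ for all but finitely many $H$.

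\emph{Step 2: $g$ preserves $M$.} All but finitely many elements of $\Delta$ are sent to roots of $M$. A root $\lambda=(a,x,b)$ has $ab\equiv1\pmod n$, so $a\neq0$. Its images $\lambda_j$ under the powers of a translation in $\Gamma$ are then distinct, and they are quadratic in $j$. The identity $\lambda=3\lambda_j-3\lambda_{2j}+\lambda_{3j}$ for large $j$ shows that $g\Delta\subset M$.

Now $\Delta$ contains $(1,x,1+x^2/2)$ for all $x\in L$, and $L$ is generated by isotropic vectors. So the span of $\Delta$ contains $(1,0,1)$, $L$ and $(0,0,n)$. The set $\Delta$ also contains a vector $(2,x,b)$ with $b$ odd and $2b\equiv1\pmod n$. Since $b-2$ is prime to $n$, we see that $\Delta$ generates $M$. Thus $g\in O(M)$.

\emph{Step 3: the action on $A$.} Let $\alpha$ be a root class. There are infinitely many $\lambda=(1,x,b)\in M^\vee$ of class $\alpha$ with $\lambda^2=-2+2/n$. They are primitive, so $m(\lambda^\perp)=2|\lambda^2|\nu_\alpha(1/n)$, and similarly for $g\lambda$. Hence $\nu_{g\alpha}(1/n)=\nu_\alpha(1/n)>0$. As $g\alpha$ is killed by $n$, it is a root class, and Lemma \ref{curve} gives $g\alpha=\pm\alpha$.

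Since $g$ preserves the discriminant form, the sign is the same for two roots whose product is nonzero modulo $n$. Let $e,e'$ be the standard basis of $U\subset T_0$ and $e''$ a generator of $\langle2\rangle$. The lattice $T_0$ is generated by the simple roots of $U\oplus E_8(-1)$, which form a connected diagram, and by the root $e-2e'+e''$. The last root has nonzero product modulo $n$ with one of the others. So $g=\pm1$ on $(\bZ/n)^{11}$, and hence on $A$.
\end{proof}

\section{The motivic measure}\label{sec:measure}
We first single out the germs which look like the quantum cohomology of $\sX_w$.

\begin{defn}
A germ is \emph{special with potential} $F(z)$ if it has coordinates $(t_0,t,z,u)$, where $z$ ranges over a nondegenerate quadratic space of dimension $11$ and $u=(u_1,\dots,u_{13})$, such that:
\begin{itemize}
\item $\partial_{t_0}$ is the unit, and the other coordinate fields span an ideal $\fm$ with $\fm^4=0$;
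\item the $\partial_{u_i}$ span $\fm^2$, and $\fm^3$ is a line subbundle with a generator $\mathsf p$;
\item $\mathsf E\equiv\partial_t$ modulo the unit and $\fm^2$;
\item the product of any three of the fields $\partial_t,\partial_{z_i}$ is $\mathsf p$ times the corresponding third derivative of $F(z)+tz^2/2$.
\end{itemize}
\end{defn}

\begin{lem}\label{intrinsic}
A special germ determines the conformal cubic $(dz^2,\partial^3F)$ up to isomorphism.
\end{lem}
\begin{proof}
The ideal $\fm$ is the nilradical. The $z$-space is the leaf space of the distribution spanned by the unit, $\mathsf E$ and $\fm^2$. On $\fm/\fm^2$ we have the class $\partial_t$ determined by $\mathsf E$, and the two $\fm^3$-valued forms $v\mapsto\partial_t*v*v$ and $v\mapsto v*v*v$. The first descends to the $z$-space, where it is $dz^2\cdot\mathsf p$. On its null cone the second also descends, and it is $\partial^3F\cdot\mathsf p$.
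\end{proof}

\begin{defn}
Let $K\supset\bR$ be algebraically closed. A germ over $K$ has \emph{modulus} $x$ if the following holds over some algebraically closed extension $K'$ of $K$. The germ is special with potential $F$, the point $x$ lies in $V'(K')$, and the formal neighbourhood of $x$ with the conformal cubic $\sC$ is isomorphic to $(dz^2,\partial^3F+C')$, where the coefficients of $C'$ are rational in $z$.
\end{defn}

\begin{lem}\label{unique}
A germ has at most one modulus, and this is a $K$-point of $V'$.
\end{lem}
\begin{proof}
Let $x,x'$ be two moduli over a common field. The pair $(V',\sC)$ is defined over a countable subfield of $\bR$, and all the other data over a countable extension of it. We embed this extension in $\bC$, over the given subfield, and lift $x,x'$ to $D$. By Lemma \ref{intrinsic} and Liouville's theorem, some $g\in O(M_\bC)$ maps one lift to the other and preserves $\sC$ up to a rational term. Proposition \ref{rigid} gives $x=x'$. In particular $x$ is fixed by $\operatorname{Aut}(K'/K)$.
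\end{proof}

For a smooth connected projective variety $W$, let $\fz(W)$ be the sum of the moduli of those irreducible factors of $\mathcal Q(W)$ over $\overline{K_W}$ which have one. It is Galois invariant, so it is an effective zero-cycle on $V$ defined over $K_W$. Fix a projective embedding of $V$, and represent $\fz(W)$ by its Chow form $\Pi_W$, scaled to have coefficients in $R_W$. We now specialize this cycle to $\bR$.

Consider the variables $Q^{d_i}$ and $u_j$, where the $d_i$ form a basis of the lattice of numerical curve classes. Call a vector $v$ of weights for these variables \emph{admissible} if, for some $m\in\bR$, the class $v|_Q-mc_1(W)$ is ample and $v(u_j)>m\deg u_j$ for all $j$. Admissible vectors form an open convex cone. An \emph{arc} assigns to each variable an element of $\bR((s))^*$, so that the vector of valuations is admissible. An element of $R_W$ has only finitely many terms of weight below a given bound, so an arc defines a homomorphism $R_W\to\bR((s))$.

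If an arc does not kill $\Pi_W$, the leading coefficient of the image of $\Pi_W$ is the Chow form of a conjugation invariant cycle on $V(\bC)$. We call it the \emph{limit} along the arc. Monomial arcs with general coefficients have a limit. The \emph{class} of an invariant effective cycle is the sum of its real points, with multiplicities, in
\[\mathsf H=H_0(V(\bR),\bF_2).\]
Non-real points come in conjugate pairs, so the class is locally constant on the real points of the Chow variety.

\begin{lem}\label{arcs}
The class of the limit does not depend on the arc. We denote it by $\mu(W)$.
\end{lem}
\begin{proof}
Given two arcs, choose admissible integral vectors $v_1,\dots,v_l$ which generate the lattice of weights, and whose cone contains the valuations of both arcs in its interior. Send each monomial to $\prod_jx_j^{m_j}$, where $m_j$ is its $v_j$-weight. This defines a map
\[R_W\to\bR[[x_1,\dots,x_l]][1/x_1\cdots x_l].\]
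After replacing $s$ by a power, which does not change the limits, both valuations are positive integral combinations of the $v_j$. Since the $v_j$ generate the lattice, the unit parts can be matched as well. So the arcs are given by substitutions $x=x^{(0)}(s)$ and $x=x^{(1)}(s)$ without constant terms.

Substituting $x=x^{(0)}(s_0)+x^{(1)}(s_1)$ gives a rational map from $\operatorname{Spec}\bR[[s_0,s_1]]$ to the Chow variety. Resolve it by blowing up closed points. The real locus of the fibre over the origin is connected, because blowing up a real point replaces it by a circle. Its image contains both limits.
\end{proof}

\begin{thm}\label{measure}
The assignment $W\mapsto\mu(W)$ extends to a group homomorphism
\[\mu:K_0(\Var/\bC)/(2,\ \bL-1)\longrightarrow\mathsf H.\]
\end{thm}
\begin{proof}
We first show, in the notation of Theorem \ref{iritani}, that
\begin{equation}\label{blowup}
\mu(\tilde W)=\mu(W)+(r-1)\mu(Z).
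\end{equation}
Moduli are compatible with field extensions. So \eqref{product} gives $\fz(\tilde W)=\fz(W)+\sum_\zeta\fz(Z)_\zeta$ over $\operatorname{Frac}\sR$, where $\fz(Z)_\zeta$ is the image of $\fz(Z)$ under the $\zeta$-th embedding.

Take $h$ ample on $W$ and $l\gg0$. Substitute $Q^d\mapsto a(d)s^{l\,h\cdot d}$ and $\tau_i\mapsto a_is^l$, where $a(\cdot)$ is a general real character and the $a_i$ are general real numbers. This defines a homomorphism $\sR\to\bC((s))$ which kills none of the Chow forms and none of the variables. Its restriction to $R_{\tilde W}$ is an arc, because $l\pi^*h-(r-1)E$ is ample. Its restrictions to $R_W$, and to $R_Z$ for real $\zeta$, are real by Theorem \ref{iritani}(1). They satisfy $v(u_j)\geq\deg u_j$ by homogeneity, so they are arcs, with $m=2$. The remaining $\fz(Z)_\zeta$ come in complex conjugate pairs, again by (1), and each pair has a limit of class zero. The number of real $\zeta$ is congruent to $r-1$ modulo $2$. Passing to limits proves \eqref{blowup}.

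The projective bundle formula follows formally. Let $\mathcal N$ be a bundle of rank $r\geq2$ on $Z$, and let $W=\bP(\mathcal N\oplus\mathcal O)\times\bP^1$. The zero section gives subvarieties $Z_1=Z\times\{0\}\subset Z_2=Z\times\bP^1$ of $W$. We can blow up $Z_1$ and then the strict transform of $Z_2$, or we can blow up $Z_2$ and then the preimage $\bP(\mathcal N)$ of $Z_1$. Both procedures give the blowup of the product of the two ideals. By \eqref{blowup},
\[r\mu(Z)+(r-1)\mu(Z_2)=(r-1)\mu(Z_2)+\mu(\bP(\mathcal N)).\]
So $\mu(\bP(\mathcal N))=r\mu(Z)$, and $\mu(\tilde W)-\mu(E)=\mu(W)-\mu(Z)$ for every blowup. By Bittner's presentation \cite{Bit}, $\mu$ extends to $K_0(\Var/\bC)$. Finally $\mu(W\times\bP^1)=2\mu(W)$, so $\mu$ kills the multiples of $\bL-1$.
\end{proof}

\section{K3 surfaces which are not $\bL$-equivalent}\label{sec:proof}

\begin{lem}\label{value}
For a standard $w$, the element $\mu(\sX_w)$ is the class of one component of $V(\bR)$, and on this component $\chi=\chi(w)$. For a K3 surface $X$ we have $\mu(X)=0$.
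\end{lem}
\begin{proof}
The germ of a K3 surface has dimension $24$, while special germs have dimension $26$. This gives the second claim.

Rational curves on $\sX_w$ have degree zero against $c_1$. So the only nonzero invariants of nonzero degree with even insertions are those with divisor insertions. The quantum algebra is therefore graded and determined by \eqref{potential}. It is local with $\fm=H^{\geq2}$, and $\fm^2=H^{\geq4}$, $\fm^3=H^6$ by the hard Lefschetz theorem. Rescale $t$ so that $\partial_t=c_1=-\varepsilon\mathsf f$, and let $\mathsf p$ be $-\varepsilon$ times the class of a point. The germ is then special, and its potential is $-1/\varepsilon$ times the part of \eqref{potential} not involving $t$.

Fourier expansion at $w$, with $e^{\beta\cdot z}$ replaced by $Q^\beta$, defines an embedding $\bR(V)\to K_{\sX_w}$, that is, a point $x$ of $V'$. The substitution $e^{\beta\cdot z}\mapsto Q^\beta e^{\beta\cdot z}$ identifies the formal neighbourhood of $x$ with the formal $z$-space. By Proposition \ref{cubic}(1), it takes $\sC$ to the conformal cubic of our germ, up to a constant cubic form. Hence $\fz(\sX_w)=x$.

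Take a monomial arc with general positive coefficients. The Fourier series defining $x$ converge along it for small $s>0$. They give points of $V^\circ$ with purely imaginary $\xi$, and these tend to the limit. We conclude by Proposition \ref{components}.
\end{proof}

\begin{thm}\label{general}
Let $N\subset L$ be a primitive sublattice of signature $(1,\rho-1)$, and let $X$ be a very general $N$-polarized K3 surface. Let $w_1,\dots,w_m\in U\oplus N$ be standard vectors with distinct symbols $\chi(w_i)$. Then the classes $[X_{w_i}]$ are linearly independent in $K_0(\Var/\bC)/(2,\bL-1)$.
\end{thm}
\begin{proof}
Otherwise, after discarding some of the vectors, we have $m\geq1$ and
\begin{equation}\label{relation}
\sum_i[X_{w_i}]\in(2,\bL-1).
\end{equation}
For each $i$ choose a positive class in $L_{w_i}\cap(U\oplus N)$. Take the quotient of the period domain of $N$-polarized K3 surfaces by a small congruence subgroup, and let $S$ be the Zariski open subset on which these classes are ample on the $X_{w_i}$. The $X_{w_i}$ form smooth projective families over $S$. These are defined over a countable field, and a very general point of $S$ is a geometric generic point over that field.

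A very general point of the curve $B$ of Lemma \ref{curve} lifts to $S$, since there the Picard lattices $L_{w_i}$ have no roots. So $S$ has a point over $\Bbbk=\overline{\bC(B)}$ at which the fibres are the geometric generic fibres of the $\sX_{w_i}$. By \cite{NS} there is a ring homomorphism from the Grothendieck ring of the field of Puiseux series over $\Bbbk$ to $K_0(\Var/\Bbbk)$. It fixes $\bL$, and it sends the generic fibre of a smooth proper family to the special fibre. Applying it along a generic formal arc through our point, we see that \eqref{relation} holds over $\Bbbk$.

The relation involves finitely many varieties and isomorphisms. After replacing $B$ by a finite cover, it therefore spreads out over a dense open subset $B^\circ\subset B$. Taking total spaces gives
\[\sum_i\bigl[\sX_{w_i}|_{B^\circ}\bigr]\in(2,\bL-1)\subset K_0(\Var/\bC).\]
Let $\mu$ be the measure constructed from this new curve $B$. The complement of $\sX_{w_i}|_{B^\circ}$ in $\sX_{w_i}$ is a disjoint union of K3 surfaces, so $\sum_i\mu(\sX_{w_i})=0$. By Lemma \ref{value}, this is a nonempty sum of distinct components of $V(\bR)$, a contradiction.
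\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose distinct primes $\ell_1,\dots,\ell_k$ not dividing $n$, such that $\ell_i$ is a non-residue modulo $p_j$ exactly when $i=j$. Let $\ell$ be their product. The summand $U(n)\subset L$ contains a primitive vector $h$ with $h^2=2n\ell$. Let $N$ be any primitive sublattice of $L$ of rank $\rho$ containing $h$. The $N$-polarized K3 surfaces have $20-\rho$ moduli, and a very general one has Picard lattice $N$. For each positive divisor $a$ of $\ell$, the vector $(a,h,n\ell/a)$ is standard and has $\chi_p=\bigl(\frac ap\bigr)$. These $2^k$ symbols are distinct, so Theorem \ref{general} applies.
\end{proof}

\textbf{Explicit examples.} For an elliptic K3 surface $X$, we denote by $J^a(X)$ its relative Jacobian of degree $a$, see \cite{MS}.

\begin{cor}\label{examples}
Let $p\equiv1\pmod8$ be a prime and let $a>0$ be a quadratic non-residue modulo $p$. The following pairs are $\bD$-equivalent and not $\bL$-equivalent:
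\begin{enumerate}
\item a very general K3 surface $X$ with Picard lattice $U(p)$, and $J^a(X)$;
\item a very general polarized K3 surface $(X,h)$ of degree $2ap$, and its moduli space of sheaves with Mukai vector $(a,h,p)$.
\end{enumerate}
\end{cor}
\begin{proof}
Take $n=p$. We have $X=X_{(0,0,1)}$, and $J^a(X)=X_{(0,e,a)}$, where $e\in U(p)$ is the class of a fibre. The vector $(0,0,1)$ has symbol $1$, while $(0,e,a)$ and $(a,h,p)$ have symbol $-1$.
\end{proof}

\section{Comparison with the Verra examples and more}\label{sec:more}
If $w,w'$ are standard and $(w,w')$ is prime to $p$, then $\chi_p(w)\chi_p(w')$ is the Legendre symbol of $(w,w')$. Up to sign, this number is the rank of the Fourier--Mukai kernel on $X_w\times X_{w'}$. The two surfaces attached to a Verra fourfold in \cite{KKM} correspond to isotropic vectors spanning $U(2)$, so their kernel has rank two. Our symbol never separates such a pair. In the same way, the relation of \cite{SZ} compares $X$ with $J^2(X)$, which Corollary \ref{examples} does not cover.

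The measure takes values in an $\bF_2$-vector space. It shows that for our pairs $[X]-[Y]$ is not killed by any integral polynomial in $\bL$ whose value at $1$ is odd. It says nothing about multiplication by $2$ or by $[\bP^1]$, so the following weaker form of Problem \ref{problem} is not settled here.

\begin{question}
Let $X$ and $Y$ be $\bD$-equivalent K3 surfaces. Is $[X]-[Y]$ always killed by some nonzero polynomial in $\bL$?
\end{question}

\begin{thebibliography}{KMPS}
\bibitem[AE]{AE} V. Alexeev, P. Engel, \emph{On lattice-polarized K3 surfaces}, preprint, 2025.
\bibitem[BB]{BB} W. Baily, A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).
\bibitem[Bit]{Bit} F. Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. 140 (2004).
\bibitem[Bo1]{Bo1} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).
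\bibitem[Bo2]{Bo2} R. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).
\bibitem[Bor]{Bor} L. Borisov, \emph{The class of the affine line is a zero divisor in the Grothendieck ring}, J. Algebraic Geom. 27 (2018).
\bibitem[Do]{Do} I. Dolgachev, \emph{Mirror symmetry for lattice polarized K3 surfaces}, J. Math. Sci. 81 (1996).
\bibitem[Ef]{Ef} A. Efimov, \emph{Some remarks on L-equivalence of algebraic varieties}, arXiv:1707.08997.
\bibitem[HM]{HM} J. Harvey, G. Moore, \emph{Algebras, BPS states, and strings}, Nuclear Phys. B 463 (1996).
\bibitem[HL]{HL} B. Hassett, K.-W. Lai, \emph{Cremona transformations and derived equivalences of K3 surfaces}, Compos. Math. 154 (2018).
\bibitem[He]{He} C. Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge Univ. Press, 2002.
\bibitem[Hu]{Hu} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.
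\bibitem[Ir1]{Ir1} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem[Ir2]{Ir2} H. Iritani, \emph{Notes on the decomposition theorem for blowups}, preprint, 2026.
\bibitem[IMOU]{IMOU} A. Ito, M. Miura, S. Okawa, K. Ueda, \emph{Derived equivalence and Grothendieck ring of varieties: the case of K3 surfaces of degree 12 and abelian varieties}, arXiv:1612.08497.
\bibitem[KKM]{KKM} G. Kapustka, M. Kapustka, R. Moschetti, \emph{Equivalence of K3 surfaces from Verra threefolds}, arXiv preprint, 2017.
\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem[KMPS]{KMPS} A. Klemm, D. Maulik, R. Pandharipande, E. Scheidegger, \emph{Noether--Lefschetz theory and the Yau--Zaslow conjecture}, J. Amer. Math. Soc. 23 (2010).
\bibitem[KS]{KS} A. Kuznetsov, E. Shinder, \emph{Grothendieck ring of varieties, D- and L-equivalence, and families of quadrics}, arXiv:1612.07193.
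\bibitem[LSS]{LSS} H.-Y. Lin, P. Sechin, E. Shinder, \emph{Tate-stable equivalence of motives}, arXiv:2612.40983.
\bibitem[Ma]{Ma} S. Ma, \emph{Fourier--Mukai partners of a K3 surface and the cusps of its K\"ahler moduli}, Internat. J. Math. 20 (2009).
\bibitem[MP]{MP} D. Maulik, R. Pandharipande, \emph{Gromov--Witten theory and Noether--Lefschetz theory}, Clay Math. Proc. 18 (2013).
\bibitem[Me]{Me} R. Meinsma, \emph{Counterexamples to the Kuznetsov--Shinder L-equivalence conjecture}, arXiv:2503.21511.
\bibitem[MS]{MS} R. Meinsma, E. Shinder, \emph{Derived equivalence for elliptic K3 surfaces and Jacobians}, Int. Math. Res. Not. (2024).
\bibitem[NS]{NS} J. Nicaise, E. Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. 217 (2019).
\bibitem[Ni]{Ni} V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).
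\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[SZ]{SZ} E. Shinder, Z. Zhang, \emph{L-equivalence for degree five elliptic curves, elliptic fibrations and K3 surfaces}, Bull. Lond. Math. Soc. 52 (2020).
\end{thebibliography}
\end{document}
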